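\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tE}{\tilde{\mathbb{E}}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{SoS and Planted Clique: The Optimal Tradeoff\\ Between Degree and Clique Size}
\author{Claude}
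\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cliques of size $\eps\sqrt n$ in $G(n,\frac12)$ can be found, or ruled out, in time $n^{O(\log(1/\eps))}$. Feige and Krauthgamer showed that the Lov\'asz--Schrijver hierarchy does no better. Hopkins, Kothari and Potechin asked whether the stronger sum of squares (SoS) hierarchy has an asymptotically better tradeoff. We show that in the polynomial time regime it does not:
\begin{enumerate}
\item For every fixed $d$, the degree $2d$ SoS relaxation of maximum clique on $G(n,\frac12)$ has value at least $2^{-Cd}\sqrt n$ with high probability, where $C$ is an absolute constant. This is optimal up to the value of $C$, and improves the bound $2^{-O(\sqrt{d\log n})}\sqrt n$ of Barak, Hopkins, Kelner, Kothari, Moitra and Potechin.
\item Consequently, the degree that SoS needs to rule out cliques of size $\eps\sqrt n$ is $\Theta(\log(1/\eps))$.
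\end{enumerate}
We restrict the pseudo-calibrated moments to graphs of treewidth at most $3d$ and correct them so that their Gaussian fluctuations become bounded. We do not prove that these moments are positive semidefinite. Instead we prove an a priori estimate that every SoS certificate obeys, and show that no certificate obeying it can detect their failure to be so.
\end{abstract}

\tableofcontents

\section{Introduction}

The largest clique in $G\sim G(n,\frac12)$ has about $2\log_2 n$ vertices, but the best upper bounds that we can certify in polynomial time are of order $\sqrt n$. The same scale governs the search for a clique planted in $G$. Alon, Krivelevich and Sudakov \cite{AKS98} observed that the constant in front of $\sqrt n$ can be bought with time. Guessing a vertex of the clique and passing to its neighborhood halves $n$, so cliques of size $\eps\sqrt n$ can be handled in time $n^{O(\log(1/\eps))}$. Later algorithms improve this exponent, but not its order of growth \cite{KM26}. Feige and Krauthgamer \cite{FK03} proved that the Lov\'asz--Schrijver hierarchy has the same tradeoff: after $d$ rounds its value is roughly $\sqrt{n/2^d}$.

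The \emph{sum of squares} hierarchy \cite{Las01,Par00} is stronger, and the moments of \cite{FK03} do not satisfy its constraints. The first lower bounds for it were polynomially smaller than $\sqrt n$ \cite{MPW15,DM15}. Hopkins, Kothari and Potechin \cite{HKP15}, and independently Raghavendra and Schramm \cite{RS15}, reached $\sqrt n/\mathrm{polylog}(n)$ at degree four by correcting those moments. The introduction of \cite{HKP15} ends by asking whether the extra strength of SoS leads to an asymptotically better tradeoff between running time and clique size.

Barak et al.\ \cite{BHKKMP19} proved the lower bound $2^{-O(\sqrt{d\log n})}\sqrt n$ at degree $2d$. This gives the right exponent of $n$. It says nothing about the tradeoff at polynomial running times, because for fixed $d$ the loss is larger than any power of $\log n$. Recently Xu, Fu, Qiao and Tao \cite{XFQT26} obtained $\Omega(\sqrt n)$ at degree four. Our main result removes the dependence of the loss on $n$ at every degree, and gives the optimal dependence on $d$. We write $\SOS_{2d}(G)$ for the value of the degree $2d$ relaxation, defined in Section~\ref{sec:program}.

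\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that for every fixed $d\ge1$, with probability $1-o(1)$ over $G\sim G(n,\frac12)$,
\[
2^{-Cd}\sqrt n\;\le\;\SOS_{2d}(G)\;\le\;3\cdot 2^{-d/2}\sqrt n .
\]
\end{theorem}

The upper bound is the standard guessing argument, which we recall in Section~\ref{sec:upper}. The lower bound is our contribution.

\begin{corollary}
For every sufficiently small fixed $\eps>0$, with probability $1-o(1)$ the least $d$ for which $\SOS_{2d}(G)<\eps\sqrt n$ is $\Theta(\log(1/\eps))$.
\end{corollary}

The theorem has three limitations. The degree is fixed as $n\to\infty$, and we prove nothing new for $d$ of order $\log n$. We do not determine the best constant $C$. Finally, as in \cite{DM15,RS15,BHKKMP19}, the size of the clique is the objective of our program, whereas \cite{HKP15,Pan21,XFQT26} impose it as an exact constraint.

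\section{Technical Overview}

\subsection{The SoS program for \textsc{Max Clique}}\label{sec:program}

The program has a variable $y_K$ for each $K\subseteq[n]$ with $|K|\le 2d$. We think of $y_K$ as the pseudo-expectation $\tE[x_K]$ of the monomial $x_K=\prod_{i\in K}x_i$. Then
\[
\SOS_{2d}(G)=\max\Big\{\sum_i y_{\{i\}}\;:\;y_\emptyset=1,\ \ y_K=0\text{ unless $K$ is a clique},\ \ (y_{I\cup J})_{|I|,|J|\le d}\succeq0\Big\}.
\]

\subsection{Where pseudo-calibration loses}

Let $g_e=\pm1$ indicate whether $e$ is an edge. The moments of \cite{BHKKMP19} are $y_K=\sum_H\lambda^{|V(H)|}\prod_{e\in H}g_e$, where $\lambda n$ is the target clique size and $H$ ranges over graphs on at most $\tau$ vertices containing $K$. Cutting each $H$ at its extreme minimum vertex separators factors the moment matrix, approximately, as $LQL^T$.

There are two losses. First, $\tau$ must grow with $n$ to make the truncation error small, and there are $2^{\Theta(\tau)}$ graphs per vertex. Second, the middle factor $Q$ contains sums such as $\sum_h\prod_{i\in X}g_{hi}$ that hang off a separator $X$. These are nearly Gaussian, and their maximum over $X$ costs a factor $\sqrt{\log n}$.

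\subsection{Correcting the moments}

To avoid the first loss we keep only graphs of treewidth at most $3d$. There are $2^{O(d)}$ of these per vertex, so the series converges once $\lambda=2^{-O(d)}/\sqrt n$, and no truncation is needed. The restriction is compatible with cutting at minimum separators.

For the second loss, note that the components hanging off $X$ add up to the exponential of a Gaussian. We replace this exponential by a trigonometric polynomial that stays close to $1$ and has the same first $2d$ coefficients. Only graphs with more than $2d$ components attached to the same set are affected. No separator of size at most $d$ can cut such a set, so the factorization survives.

\subsection{Analyzing the corrected moments}

The restriction has a price. In \cite{BHKKMP19}, the errors caused by overlaps between the three factors are themselves of the form $LQ'L^T$. After the restriction they are not, and we do not claim that our moment matrix is positive semidefinite.

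We pair the moments with an optimal dual certificate instead. The certificate assigns a vector $u_\sigma$ to each graph $\sigma$ that can occur in $L$, and the overlap errors are at most $n^{-1/4}$ times products of norms of such vectors. Theorem~\ref{thm:apriori} bounds all these norms, for every certificate, with a loss of $2^{O(d)}$ per vertex and $n^{o(1)}$ overall. The gain $n^{-1/4}$ then makes the errors negligible.

To prove that estimate, we take the $\sigma$ for which a weighted norm of $u_\sigma$ is largest and glue two copies of $\sigma$ together. The certificate satisfies a linear identity for the glued graph, with one term for each way of splitting it. One term is $\|u_\sigma\|^2$. We design a potential for which all other terms are nonnegative or much smaller, which is a contradiction unless $\sigma$ is empty. The range of the potential must not depend on the size of $\sigma$. For this we pack all but boundedly many vertices into highly connected boxes, and show that separators can cut into a box only boundedly often.

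\subsection{Related Work}

We borrow pseudo-calibration and the factorization at extreme separators from \cite{BHKKMP19}, and the idea of correcting a natural set of moments from \cite{HKP15,RS15}. Graph matrices were developed in \cite{AMP16}. Our norm bound uses the separator form of the trace method from \cite{AMP16,JPRTX21}, with a count adapted to bounded treewidth. Sharp logarithmic factors for a fixed graph matrix are studied in \cite{XFQT26}, and sharp constants at degree two in \cite{PX26}. Working with dual certificates in average-case SoS goes back at least to \cite{HKPRSS17}.

The threshold $3d$ is suggested by work of Roberson and Seppelt \cite{RS23}, who relate level $d$ of the hierarchy for graph isomorphism to a class of treewidth $3d-1$. Kunisky and Mao \cite{KM26} use signed counts of bounded treewidth graphs in algorithms for planted clique. Our boxes are a vertex version of the well-linked sets of graph minor theory. The last coordinate of our potential uses reflection positivity of homomorphism counts, and the fact that these counts determine a graph \cite{Lov12}. The product rule of Section~\ref{sec:products} is a form of Wick's formula.

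\paragraph{Overview of the rest of the paper.}
Section~\ref{sec:prelims} fixes notation and Section~\ref{sec:moments} defines the moments. Section~\ref{sec:tools} develops norm bounds and the factorization. Section~\ref{sec:apriori} proves the a priori estimate. Section~\ref{sec:analysis} proves the lower bound and Section~\ref{sec:upper} the upper bound.

\section{Preliminaries}\label{sec:prelims}

We use the following notation throughout.
\begin{enumerate}
\item $d$ is fixed and $n\to\infty$. Constants in $O(\cdot)$ are absolute. The numbers $\Lambda_0\le\Lambda_1\le\cdots$ are all $2^{O(d)}$.
\item $a\lesssim b$ means $a\le n^{o(1)}b$, where the $o(1)$ depends only on $n$ and $d$. This absorbs functions of $d$ and powers of $\log n$.
\item $\chi_R=\prod_{e\in E(R)}g_e$, and $\kappa(K)=\prod_{e\subseteq K}(1+g_e)$. Thus $\kappa(K)$ is $2^{\binom{|K|}2}$ on cliques and $0$ elsewhere.
\item $N(U)$ is the set of vertices outside $U$ with a neighbor in $U$, and $N[U]=U\cup N(U)$.
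\end{enumerate}

From now on $\omega=\SOS_{2d}(G)$. The uniform distribution on all cliques is strictly feasible for the program indexed by cliques. So strong duality gives the following.

\begin{fact}[The certificate]\label{fact:dual}
There are vectors $b_I$ for $|I|\le d$, with $b_I=0$ unless $I$ is a clique, such that every $y$ supported on cliques satisfies
\begin{equation}\label{eq:dual}
\sum_{I,J}y_{I\cup J}\ip{b_I,b_J}=\omega\,y_\emptyset-\sum_i y_{\{i\}} .
\end{equation}
In particular $\|b_\emptyset\|^2=\omega$.
\end{fact}

A \emph{separator} between vertex sets $I$ and $J$ is a set meeting every $I$--$J$ path. It may intersect $I$ and $J$. Its \emph{reach} from $I$ is the set of vertices joined to $I$ by a path that avoids it. A \emph{separation} is a cover of the vertices by $V_1\supseteq I$ and $V_2\supseteq J$ with no edge between $V_1\setminus V_2$ and $V_2\setminus V_1$. Its separator is $V_1\cap V_2$. We use Menger's theorem freely, together with the following standard consequence of submodularity.

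\begin{fact}\label{fact:lattice}
If $(V_1,V_2)$ and $(V_1',V_2')$ are minimum separations, then so are their meet $(V_1\cap V_1',V_2\cup V_2')$ and their join $(V_1\cup V_1',V_2\cap V_2')$. There is a unique minimum separator \emph{closest to $I$}, whose reach is contained in that of every other.
\end{fact}

\begin{fact}\label{fact:count}
Fix at most $d$ labelled vertices. Up to isomorphism, there are $2^{O(dk)}$ graphs of treewidth at most $23d$ that have $k$ further vertices and no edge between labelled vertices.
\end{fact}
\begin{proof}
Add the labelled vertices to every bag of a tree decomposition. We may assume that the root bag consists of them and some dummy vertices, and that every other bag replaces one vertex of its parent by a new vertex. Record the tree, the replaced vertices, and the neighbors of each new vertex in its bag.
\end{proof}

\begin{definition}[Ribbons and shapes]
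A \emph{ribbon} is a graph $R$ on a subset of $[n]$ with two \emph{boundaries} $A,B$. These are possibly overlapping tuples of at most $d$ distinct vertices. The remaining vertices are \emph{interior} and must not be isolated. A \emph{shape} $\alpha$ is an isomorphism class of ribbons. It has $v(\alpha)$ vertices, its minimum separators between $A$ and $B$ have size $\sep(\alpha)$, and we put $|\alpha|=v(\alpha)-(|A|+|B|)/2$. Its matrix is
\[
M_\alpha(A,B)=n^{-|\alpha|/2}\sum_{R\text{ of shape $\alpha$ with boundaries }A,B}\chi_R .
\]
A shape is a \emph{middle shape} if $|A|=|B|=\sep(\alpha)$. A shape with boundaries $A,I$ is \emph{strict} if $A$ is its only minimum separator, $A$ contains no edge, and all other vertices are in the reach of $A$ from $I$.
\end{definition}

We write $\alpha^T$ for $\alpha$ with its boundaries exchanged. The shape $\gamma\circ\sigma$ is obtained by gluing the second boundary of $\gamma$ to the first boundary of $\sigma$. Note that $|\gamma\circ\sigma|=|\gamma|+|\sigma|$. If $S$ is the minimum separator closest to $I$, then $S$ and its reach, without the edges inside $S$, form a strict shape with boundaries $S,I$. Doing this at both ends writes any shape as $\sigma_1^T\circ\gamma\circ\sigma_2$, with $\sigma_1,\sigma_2$ strict and $\gamma$ a middle shape. These \emph{parts} are unique up to the ordering of the two separators. Conversely, any such triple is the set of parts of its composite.

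To keep track of overlaps we mark vertices. The matrix $\hat M_\alpha^s$ has rows $(A,W)$ and columns $(B,W')$, where $W,W'\subseteq[n]$ are sets. Its entry is the sum defining $M_\alpha(A,B)$, restricted to ribbons with $W\subseteq V(R)\setminus A$, $W'\subseteq V(R)\setminus B$, and $s$ disjoint paths from $A\cup W$ to $B$.

For a tuple $I$ let $\bb(I)=n^{-|I|/4}b_I$, and define
\[
u_\alpha=M_\alpha\bb,\qquad T(\alpha)=\ip{\bb,M_\alpha\bb}.
\]
Let $\hat u_\alpha(A,W)$ be the sum defining $u_\alpha(A)$, restricted to ribbons with $W\subseteq V(R)\setminus A$. Let $u_\alpha^+$ be the part of $\hat u_\alpha$ with $W\ne\emptyset$.

\section{The Corrected Moments}\label{sec:moments}

Put $\eps=2^{-d-3}$, $\theta=12d(d+1)^2/\eps$ and $\Xi=d\theta$. For $-d\le k\le d$ and $j\ge0$ let
\[
a_k=\prod_{\substack{-d\le l\le d\\ l\ne k}}\frac{(\mathrm i\theta)^{-1}-l}{k-l},\qquad c_j=\sum_k a_k(\mathrm ik\theta)^j .
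\]
The $c_j$ are real because $a_{-k}=\overline{a_k}$. For $k\ne0$ we have $|a_k|\le(d+1)^2/\theta$, since $(d+k)!(d-k)!\ge d!^2$. Together with Lagrange interpolation this gives
\begin{equation}\label{eq:c}
c_j=1\ \text{ for } j\le 2d,\qquad \sum_{k\ne0}|a_k|\le\eps/6,\qquad |c_j|\le\Xi^j .
\end{equation}

\begin{definition}[Corrected moments]\label{def:moments}
Let $H$ be a graph with a set $K$ of at most $2d$ \emph{roots}. It is \emph{admissible} if adding a clique on $K$ gives a graph of treewidth at most $3d$. An \emph{$X$-component} is a component $C$ of $H-X$ that contains no root and has $N(C)=X$. Let $j_H(X)$ be the number of $X$-components, and put
\[
\mu(H)=\mathbf 1[H\text{ is admissible}]\prod_{|X|\le d}c_{j_H(X)},\qquad y_K=\sum_H\mu(H)\lambda^{|V(H)|}\chi_H .
\]
The sum is over graphs with $K\subseteq V(H)\subseteq[n]$ and no isolated vertex outside $K$, and $\lambda=\xi/\sqrt n$.
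\end{definition}

The parameter $\xi=2^{-O(d)}$ is chosen last, small enough for finitely many conditions below. The roots of a shape are its boundary vertices. Edges inside $K$ do not affect $\mu$, so $y_K$ has a factor $\kappa(K)$ and $y$ is supported on cliques.

\begin{theorem}[Lower bound in Theorem~\ref{thm:main}, formal]\label{thm:formal}
With probability $1-o(1)$, we have $\omega\ge\xi\sqrt n/4$.
\end{theorem}

We need two properties of $\mu$.

\begin{lemma}\label{lem:musize}
If $H$ has $h$ non-root vertices, then $|\mu(H)|\le\Xi^{4h}$.
\end{lemma}
\begin{proof}
For each $X$ with $|X|\le d$ and $j_H(X)>2d$, list all $X$-components except one of largest size. It suffices to show that the listed sets form a laminar family. Then there are at most $2h$ of them, and the relevant $j_H(X)$ add up to at most $4h$.

Suppose a listed $X$-component $C$ and a listed $X'$-component $C'$ cross. Then $C$ meets $X'$ and $C'$ meets $X$. Some $X$-component avoids $X'$, so $X\setminus X'$ lies in a single component of $H-X'$, namely $C'$. Hence every other $X'$-component avoids $X$. Being adjacent to $X'\cap C$, it is a proper subset of $C$. This applies to the unlisted one, so $|C'|<|C|$. By symmetry $|C|<|C'|$, a contradiction.
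\end{proof}

\begin{lemma}\label{lem:mucut}
Let $H$ have roots $I\cup J$ with $|I|,|J|\le d$. Let $(V_1,V_2)$ be a minimum separation with separator $S$, and give $H_1=H[V_1]$ and $H_2=H[V_2]$ the roots $I\cup S$ and $S\cup J$. Then $H$ is admissible if and only if $H_1$ and $H_2$ are. Moreover $j_H(X)=j_{H_1}(X)+j_{H_2}(X)$ if $X\subseteq V_1$ or $X\subseteq V_2$, and $j_H(X)\le d$ otherwise. In particular, $\mu(H)=\mu(H_1)\mu(H_2)$ if no $X\subseteq S$ has $X$-components on both sides.
\end{lemma}
\begin{proof}
Contracting $|S|$ disjoint paths from $S$ to $J$ shows that $H_1$ with its root clique is a minor of $H$ with its root clique. The same holds for $H_2$. Conversely, tree decompositions for $H_1$ and $H_2$ can be joined through the bag $I\cup S\cup J$.

If $X\subseteq V_1$, then every vertex of $S\setminus X$ has a path to $J$ avoiding $X$. So $X$-components avoid $S$, which gives the formula. The case $X\subseteq V_2$ is symmetric. Otherwise every $X$-component meets $S$.
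\end{proof}

\section{Tools}\label{sec:tools}

\subsection{Norms of graph matrices of bounded treewidth}

The point of the next lemma is that the loss per vertex does not depend on $n$.

\begin{lemma}\label{lem:norm}
There is $\Lambda_0$ such that with probability $1-o(1)$, for all $s\le d$ and all shapes $\alpha$ of treewidth at most $23d$,
\[
\|\hat M_\alpha^s\|\lesssim\Lambda_0^{|\alpha|}\,n^{(|A|+|B|)/4-s/2}.
\]
In particular $\|M_\gamma\|\lesssim\Lambda_0^{|\gamma|}$ for every such middle shape $\gamma$.
\end{lemma}
\begin{proof}
Write $v=v(\alpha)$ and $\hat M=\hat M_\alpha^s$. There are $2^{O(dv)}$ shapes with $v$ vertices. For $v>\log^2n$ the claim follows from $\E\|\hat M\|_F^2\le4^vn^d$, Markov's inequality and a union bound.

Let $v\le\log^2n$ and fix an integer $q$. Expand $\mathrm{Tr}(\hat M^T\hat M)^q$ as a sum over closed walks of ribbons $R_1,\dots,R_{2q}$ that start at a column. The marks can be chosen in at most $4^{qv}$ ways. A walk has expectation $0$ unless every edge occurs in at least two ribbons, so consider such a walk.

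Call a vertex of $R_j$ \emph{old} if it occurs in an earlier ribbon, and \emph{open} if it occurs in a later one. The starting tuple counts as old in $R_1$ and as open in $R_{2q}$. Every vertex is old or open, and the ends of an edge are both old or both open. One of $A\cup W$ and $B$ is old and the other is open. So the set $Z_j$ of vertices that are both old and open separates them, and $|Z_j|\ge s$. Put $z=\sum_j|Z_j|$. Counting first and last occurrences shows that the walk has at most $qv-z/2+d$ distinct vertices.

Let $Y$ be the union of all $Z_j$ and all boundaries, so $|Y|\le z+2qd$. A vertex outside $Y$ lies in exactly two ribbons $R_i,R_j$ and has the same edges in both. Let $H_{ij}$ consist of the $k_{ij}$ such vertices, their edges, and $Y$. It has treewidth at most $23d$, so by Fact~\ref{fact:count} it has at most $2^{O(d(k_{ij}+|Y|))}(k_{ij}+|Y|)^{|Y|}$ isomorphism types over $Y$. Each $R_j$ has $O(d|Y|)$ edges inside $Y$. The walk is determined by these data, the boundaries, the sets $V(R_j)\cap Y$, and the positions of the distinct vertices in $[n]$. Since $\sum k_{ij}\le qv$, the number of walks is at most
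\[
\sum_{z\ge2qs}n^{qv-z/2+d}\,2^{O(dqv)}(\log n)^{C'(z+1)}\le n^{q(v-s)+d+1}\,2^{O(dqv)}
\]
for large $n$, where $C'$ depends only on $q$ and $d$. Markov's inequality and a union bound give the claim with a factor $n^{(d+2)/2q}$, and with $\Lambda_0$ independent of $q$. Finally let $q$ tend to infinity slowly.
\end{proof}

From now on we assume that the event in Lemma~\ref{lem:norm} holds.

\subsection{Solid sets}

\begin{definition}
A nonempty set $U$ of vertices \emph{splits} if there are partitions $U=U_1\cup Z\cup U_2$ and $N(U)=N_0\cup N_1\cup N_2$ with $|Z|<\min(|N_1|,|N_2|)$, no edge between $U_1$ and $U_2\cup N_2$, and no edge between $U_2$ and $N_1$. Otherwise $U$ is \emph{solid}. A shape is \emph{tame} if every solid set of interior vertices induces a graph of treewidth at most $20d$.
\end{definition}

Whether $U$ is solid depends only on the edges meeting $U$. So the pieces obtained by cutting a tame shape along separators are tame. When $U$ splits, $N(U_1)$ and $N(U_2)$ are subsets of $N(U)\cup Z$ that are strictly smaller than $N(U)$. Splitting the interior recursively, with bags $N(U)\cup Z$, shows that \emph{tame shapes have treewidth at most $23d$}.

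\begin{lemma}\label{lem:cut}
Let $S$ be the minimum separator between $I$ and $J$ closest to $I$, and let $L$ be its reach. Let $U$ be a solid set disjoint from $I\cup J$. Put $Z=U\cap S$, $N_1=N(U)\cap L$ and $N_2=N(U)\setminus(L\cup S)$.
\begin{enumerate}
\item If $N_1=\emptyset$, then $U$ is disjoint from $L\cup S$.
\item If $N_1\ne\emptyset$, then $|N_2|=|Z|<|N_1|$. In any system of $|S|$ disjoint $I$--$J$ paths, each vertex of $N_2$ lies on a path through $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $(S\setminus Z)\cup N_1$ is a separator with reach inside $L\setminus N_1$. Hence $|N_1|>|Z|$ unless both sets are empty, and the first claim follows. If $N_1\neq\emptyset$, then solidity gives $|N_2|\le|Z|$. Each path meets $S$ once, so the $|Z|$ paths through $Z$ leave $U$ through distinct vertices of $N_2$.
\end{proof}

The \emph{double} of a strict shape $\sigma$ with boundaries $A,I$ is the graph $\sigma^T\circ\sigma$, rooted at the union $K$ of the two copies of $I$. By Fact~\ref{fact:lattice}, $A$ is the only minimum separator between these copies.

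\begin{lemma}\label{lem:double}
Every solid set of non-roots in the double lies in the interior of one copy of $\sigma$. So the double of a tame strict shape is tame.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cut} from both sides. If $N(U)$ met both copies of $V(\sigma)\setminus A$, each intersection would be smaller than the other. So it misses one of them, and the first claim of Lemma~\ref{lem:cut} applies.
\end{proof}

\subsection{Factorization up to overlaps}

Let $\Lambda_1=2\Lambda_0$ and define
\[
\Gamma=\max_{\sigma\text{ tame and strict}}\Lambda_1^{-|\sigma|}\|u_\sigma\| .
\]
The edgeless shapes with $A=I$ are strict, so $\|\bb\|\lesssim\Gamma$. By Lemma~\ref{lem:norm}, every matrix attached to a tame shape $\alpha$ has norm at most $n^{O(d)}\Lambda_0^{|\alpha|}$. Since $\Lambda_1=2\Lambda_0$, the two lemmas below are automatic when $v(\alpha)>\log^2n$. In their proofs we therefore assume $v(\alpha)\lesssim1$.

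For ribbons $R,R'$ with a common boundary $S$, we remove the condition that they meet only in $S$ by means of
\begin{equation}\label{eq:ie}
\mathbf 1[V(R)\cap V(R')=S]=\sum_{W\subseteq(V(R)\cap V(R'))\setminus S}(-1)^{|W|}.
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $\alpha$ be tame, with boundaries $A,I$. Then $\|\hat u_\alpha\|\lesssim n^{(|A|-\sep(\alpha))/4}\Lambda_1^{|\alpha|}\Gamma$. If $\alpha$ is strict, then $\|u_\alpha^+\|\lesssim n^{-1/4}\Lambda_1^{|\alpha|}\Gamma$.
\end{lemma}
\begin{proof}
Cut each marked ribbon $(R,W)$ at the minimum separator $S$ between $A\cup W$ and $I$ closest to $I$. This gives a strict ribbon with boundaries $S,I$, and an inner ribbon that contains $W$ and has $|S|$ disjoint paths from $A\cup W$ to $S$. Conversely, any two such ribbons meeting only in $S$ arise in this way. By \eqref{eq:ie},
\[
\hat u_\alpha=\sum_{\gamma\circ\sigma=\alpha}\frac1{|S|!}\,\hat M_\gamma^{|S|}\,\Sigma\,\hat u_\sigma ,
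\]
where $\sigma$ is strict and $\Sigma$ is the diagonal matrix of signs $(-1)^{|W'|}$. There are at most $(v(\alpha)+1)^d\lesssim1$ terms. By Lemma~\ref{lem:norm}, each has norm $\lesssim n^{(|A|-|S|)/4}\Lambda_0^{|\gamma|}\|\hat u_\sigma\|$, and only terms with $|S|\ge\sep(\alpha)$ occur.

If $\alpha$ is strict and $W\ne\emptyset$, then $|S|>|A|$, because $A$ does not separate $W$ from $I$. We also have $\|\hat u_\sigma\|\le\|u_\sigma\|+\|u_\sigma^+\|$. So the second claim follows by downward induction on $|A|\le d$, and the first claim follows from it.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\alpha=\sigma_1^T\circ\gamma\circ\sigma_2$ be a tame shape written in terms of its parts. Let $m\le d!^2$ be the number of orderings of the two separators of a fixed ribbon that give these three shapes. Then
\[
\Big|T(\alpha)-\tfrac1m\ip{u_{\sigma_1},M_\gamma u_{\sigma_2}}\Big|\lesssim n^{-1/4}\Lambda_1^{|\alpha|}\Gamma^2 .
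\]
\end{lemma}
\begin{proof}
Put $\alpha'=\gamma\circ\sigma_2$. By \eqref{eq:ie}, $m_1T(\alpha)=\ip{\hat u_{\sigma_1},\Sigma\hat u_{\alpha'}}$, and $m_2u_{\alpha'}$ differs from $M_\gamma u_{\sigma_2}$ by a signed submatrix of $\hat M_\gamma^{\sep(\gamma)}$ applied to $u_{\sigma_2}^+$. Here $m_1$ and $m_2$ count orderings of the first and second separator, and $m_1m_2=m$. Now apply Lemmas~\ref{lem:norm} and~\ref{lem:overlap}.
\end{proof}

\section{An A Priori Estimate for Certificates}\label{sec:apriori}

\begin{theorem}\label{thm:apriori}
On the event of Lemma~\ref{lem:norm}, $\Gamma\lesssim\sqrt\omega$.
\end{theorem}

Since $b_I$ vanishes off cliques, deleting the edges inside $I$ does not change $u_\sigma$. In this section all strict shapes are tame and have no such edges.

\subsection{The potential}

A \emph{decoration} of a strict shape is a family of solid sets $U$ of interior vertices, called \emph{boxes}. The boxes are pairwise disjoint and non-adjacent, and satisfy $|N(U)|\le2d$. The double inherits two copies of each box. Its remaining vertices form the \emph{skeleton} $Y$. The following notions refer to the decorated double.

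A vertex $z\in N(U)$ is \emph{paired} if it is not a root and there is another box $U'$ such that $z\in N(U')$ and all neighbors of $z$ lie in $N[U]\cup N[U']$. The box $U'$ is then unique, and we put $F_z=N(U)\cap N(U')$. If $z$ is not paired, we put $F_z=\emptyset$.

A set $F\subseteq N(U)$ is \emph{loose} for $U$ if there are a partition $U=U_1\cup Z\cup U_2$ and a set $N_2\subseteq\{z\in F:F_z=F\}$ such that $|N_2|=|Z|>0$ and no edge joins $U_2\cup N_2$ to $U_1\cup(N(U)\setminus F)$. Informally, a separator containing $F$ could be pushed into $U$ by trading $N_2$ for $Z$.

The potential of a decorated shape $\sigma$ is the vector $p(\sigma)=(p_1,\dots,p_7)$, where
\begin{align*}
p_1&=|Y|+\sum_U(d+3)^{|N(U)|}, & p_2&=-\sum_U\sum_{z\in N(U)}|F_z|,\\
p_3&=\sum_U\#\{\text{loose sets for }U\}, & p_4&=\sum_U\#\{N(C):C\text{ a component of }U\},\\
p_5&=|K|, & p_6&=\#\{\text{edges inside }Y\},
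\end{align*}
and $p_7=-\log\nu$ is defined below.

A set $U$ with $|N(U)|\le b\le2d$ can be decorated at cost at most $(d+3)^b$, counting $1$ for each unboxed vertex and $(d+3)^{|N(U')|}$ for each box $U'$. The cost is strictly smaller unless $U$ is solid and $|N(U)|=b$. This follows by splitting recursively, since $2(d+3)^{b-1}+d<(d+3)^b$. So every strict shape has a decoration with $p_1\le P:=3d+2(d+3)^{2d}$. We only use decorations with $p_1\le2P$.

To define $\nu$, regard the decorated double as a structure on $Y$. It has roots and edges. In addition, each box $U$ and each ordering of $N(U)$ give a tuple, labelled by the isomorphism class of the graph of edges meeting $U$ with that ordered boundary. Take independent variables, uniform in $[0,1]$, as follows: one for each element of $[2P]$ and each status (root or non-root), one for each unordered pair from $[2P]$ (repetition allowed), and one for each label and each tuple from $[2P]$. A map $Y\to[2P]$ selects a variable for every vertex, edge and labelled tuple. Let $\nu$ be the expectation of the sum, over all maps, of the product of the selected variables.

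Renaming labels does not change $\nu$. So \emph{the vector $p$ takes only finitely many values, in a set depending only on $d$}.

\begin{lemma}[Progress]\label{lem:progress}
Let $\sigma$ be decorated with $p_1(\sigma)\le P$. Write the roots of its double as $K=I_1\cup I_2$ with $|I_1|,|I_2|\le d$, and add any set of edges between $I_1\setminus I_2$ and $I_2\setminus I_1$. Let $\sigma_1,\gamma,\sigma_2$ be the parts of the resulting shape with boundaries $I_1,I_2$. Then at least one of the following holds.
\begin{enumerate}
\item The shapes $\sigma_1,\sigma_2$ can be decorated so that $\frac12(p(\sigma_1)+p(\sigma_2))$ is lexicographically smaller than $p(\sigma)$.
\item $\ip{u_{\sigma_1},M_\gamma u_{\sigma_2}}=\|u_{\sigma_1}\|^2$.
\end{enumerate}
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:apriori}]
The vectors $p$ and their pairwise averages form a finite set. Choose a linear function $\Phi$ that orders this set lexicographically with gaps at least $1$, and let $R_0=R_0(d)$ be its range. Fix $0<\delta<1/(8R_0)$. Choose the decorated shape $\sigma$ that maximizes
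\[
n^{-\delta\Phi(p(\sigma))}\,\Lambda_1^{-2|\sigma|}\,\|u_\sigma\|^2 .
\]
The maximum is positive because of the empty shape. The decoration minimizes $p_1$, so $p_1(\sigma)\le P$. Also
\begin{equation}\label{eq:gamma}
\Gamma^2\le n^{\delta R_0}\Lambda_1^{-2|\sigma|}\|u_\sigma\|^2 .
\end{equation}
We show that $\sigma$ is empty for large $n$. Then $\Gamma^2\le n^{\delta R_0}\omega$, and the theorem follows since $\delta$ is arbitrary.

Suppose $\sigma$ is not empty, and let $H$ be its double, with the roots in a fixed order. For $|K'|=|K|$, let $y'_{K'}$ be $\kappa(K')n^{-|V(H)|/2}$ times the sum of $\chi_R$ over all orderings of $K'$ and all copies $R$ of $H$ with those ordered roots. Let $y'$ vanish on sets of other sizes. The right side of \eqref{eq:dual} for $y'$ is zero if $|K|\ge2$. If $|K|=1$, then $H$ is a single vertex and the right side is negative.

On the left side, the factors of $\kappa(K')$ inside $I_1$ or $I_2$ are constant wherever $b_{I_1},b_{I_2}\ne0$. Expanding the other factors gives
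\[
\sum_\alpha w_\alpha T(\alpha)\le0,\qquad 1\le w_\alpha\le2^{d^2},
\]
where $\alpha$ runs over the boundedly many shapes described in Lemma~\ref{lem:progress}. These are tame by Lemma~\ref{lem:double}, and $|\alpha|\le2|\sigma|+d$.

Apply Lemma~\ref{lem:factor} to each term. By \eqref{eq:gamma}, the total error is $\lesssim n^{-1/8}\|u_\sigma\|^2$. The shape $\sigma^T\circ\sigma$ contributes at least $d!^{-2}\|u_\sigma\|^2$. A term in the second case of Lemma~\ref{lem:progress} is nonnegative. For a term in the first case, the maximality of $\sigma$ gives
\[
|\ip{u_{\sigma_1},M_\gamma u_{\sigma_2}}|\lesssim\Lambda_0^{|\gamma|}\|u_{\sigma_1}\|\|u_{\sigma_2}\|\lesssim n^{-\delta}\|u_\sigma\|^2 .
\]
So the sum is positive for large $n$, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:progress}}

Let $S_i$ be the minimum separator closest to $I_i$ and $L_i$ its reach. Put $s=|S_i|$ and fix $s$ disjoint $I_1$--$I_2$ paths. We compare the coordinates in order. At each step we show that the average does not increase, and then assume that it stays the same.

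\paragraph{The coordinate $p_1$.}
Call a box \emph{$i$-live} if it has a neighbor in $L_i$. By Lemma~\ref{lem:cut}, a $1$-live box has more neighbors in $L_1$ than in $L_2$, and symmetrically. So no box is live for both sides. For a $1$-live box $U$, define $Z,N_1,N_2$ as in Lemma~\ref{lem:cut}, and put $N_0=N(U)\cap S_1$. Its \emph{remnant} $U^*=U\cap L_1$ has all its neighbors in $N_1\cup N_0\cup Z$, a set of size $|N(U)|$. Decorate $\sigma_1$ by keeping each remnant that is solid and has this whole set as its neighborhood. Decorate the other remnants at strictly smaller cost. Do the same for $\sigma_2$.

Each of the $s$ paths contains a vertex of $Y\setminus(L_1\cup L_2)$. This is its vertex in $S_1$, unless that vertex lies in a box, in which case it is its vertex in $N_2$. So $|Y\cap L_1|+|Y\cap L_2|+s\le|Y|$, and the average of $p_1$ does not increase. In particular $p_1(\sigma_i)\le2P$. In the case of equality, every box is live, every remnant is kept, and $|Y\setminus(L_1\cup L_2)|=s$.

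For $p_2,p_3,p_4$ it is now enough to compare a $1$-live box $U$ with the box $U^*$ in the double of $\sigma_1$. Put $F=N_0\cup N_2$ and $F^*=N_0\cup Z$, so that $|F|=|F^*|$. Write $F_z^*$ for the sets $F_z$ belonging to $U^*$. By Lemma~\ref{lem:cut}, the sets $N_2$ of distinct $1$-live boxes are disjoint.

\paragraph{The coordinate $p_2$.}
Each vertex of $Z$ is paired between $U^*$ and its mirror copy, with $F_z^*=F^*$. Now let $z\in N(U)$ be paired with $U'$.
\begin{itemize}
\item If $z\in N_1$, then $U'$ is $1$-live, and disjointness gives $F_z\cap N_2=\emptyset$. So $z$ is paired with the remnant of $U'$, and $F_z^*\supseteq F_z$.
\item If $z\in N_2$, then $U'$ is not $1$-live, by disjointness. So $F_z\subseteq F$.
\item Suppose $z\in N_0$. The path through $z$ continues to a vertex of $N[U]\cup N[U']$ outside $L_1\cup S_1$. This vertex cannot lie in the closed neighborhood of a $1$-live box. Otherwise the path would meet the set $N_2$ of that box, which is covered by other paths. So $U'$ is not $1$-live. Hence $F_z\subseteq F$, and $z$ is paired with the mirror copy of $U^*$, with $F_z^*=F^*$.
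\end{itemize}
So $\sum_z|F_z|$ does not decrease. In the case of equality, $F_z=F$ for all $z\in N_2$, and $F_z^*=F_z$ for all $z\in N_1$.

\paragraph{The coordinate $p_3$.}
If $Z\ne\emptyset$, then $F$ is loose for $U$, as witnessed by the cut that $S_1$ makes. Now let $F'$ be loose for $U^*$, with witness $U_1',Z',U_2',N_2'$.

Suppose $N_2'$ meets $S_1$. Then $F'=F^*$, and the vertices of $N_2'$ are paired with the mirror copy of $U^*$. All their neighbors in $L_1$ therefore lie in $N[U^*]$. So $(S_1\setminus N_2')\cup Z'$ is a second minimum separator of $\sigma_1$, which contradicts strictness.

Hence $N_2'\subseteq N_1$, and $F'=F_z$ for $z\in N_2'$. This set meets $N_1$, so $F'\ne F$, and it avoids $Z$ and $N_2$. The set $U_2'\cup N_2'$ lies in $L_1$, so it has no edges to vertices outside $L_1\cup S_1$. Adding $U\setminus U^*$ to $U_1'$ thus shows that $F'$ is loose for $U$. So the number of loose sets does not increase, and it drops if $Z\ne\emptyset$. In the case of equality, $Z=N_2=\emptyset$ for every box.

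\paragraph{The coordinate $p_4$.}
Now $U^*$ is the union of those components of $U$ that have a neighbor in $N_1$. So the number of neighborhoods drops unless $U^*=U$. In the case of equality, every box lies in $L_1$ or $L_2$. Only $s$ vertices then lie outside $L_1\cup L_2$, so $S_1=S_2=:S$.

\paragraph{The coordinates $p_5$ and $p_6$.}
The doubles of $\sigma_1$ and $\sigma_2$ have $2|K|-|S\cap(I_1\triangle I_2)|$ roots in total. In the case of equality $S\cap K=I_1\cap I_2$. Then no edges were added, since an added edge must have an end in $S$. Next, the average of $p_6$ drops by the number of edges inside $S$. In the case of equality there are none. Order $S_1$ and $S_2$ in the same way, which does not change the inner product in the lemma. Then $M_\gamma$ is the identity, and the decorated double of $\sigma$ is the union of the decorated shapes $\sigma_1$ and $\sigma_2$.

\paragraph{The coordinate $p_7$.}
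For $\psi:S\to[2P]$, let $m_\psi$ be the product of the variables selected by the vertices of $S$. Let $h_{i,\psi}$ be the sum, over extensions of $\psi$ to the skeleton of $\sigma_i$, of the product of the remaining selected variables. Then
\[
\nu(\sigma)=\E\sum_\psi m_\psi h_{1,\psi}h_{2,\psi},\qquad \nu(\sigma_i)=\E\sum_\psi m_\psi h_{i,\psi}^2 .
\]
By Cauchy--Schwarz the average of $p_7$ does not increase. In the case of equality, $h_{1,\psi}$ and $h_{2,\psi}$ are proportional polynomials for every $\psi$. Take an injective $\psi$, and the monomial of $h_{1,\psi}$ given by an injective extension. This monomial also occurs in $h_{2,\psi}$. That gives a bijection of skeletons which fixes $S$ and preserves roots, edges and labelled tuples. So $\sigma_1$ and $\sigma_2$ are isomorphic up to the order of the roots, and $u_{\sigma_1}=u_{\sigma_2}$. \qed

\section{Analyzing the Corrected Moments}\label{sec:analysis}

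For $0\le s\le d$, define a vector and a matrix indexed by $s$-tuples:
\[
\zz_s(A)=\mathbf 1[A\text{ is a clique}]\sum_\sigma\frac{\xi^{|\sigma|+|I|/2}}{|I|!}\,\mu(\sigma)\,u_\sigma(A),\qquad
Q_s=\frac1{s!}\sum_\gamma2^{\binom s2-\binom{|A\cap B|}2}\xi^{|\gamma|}\mu(\gamma)M_\gamma .
\]
Here $\sigma$ ranges over strict shapes with $|A|=s$. The shape $\gamma$ ranges over middle shapes with $|A|=s$ and no edge inside $A$ or inside $B$. The vector $\zz_s$ is symmetric in the order of $A$. Admissible shapes are tame. By Fact~\ref{fact:count} and Lemma~\ref{lem:musize} we may take $\xi$ so small that
\begin{equation}\label{eq:sum}
\sum_\alpha\xi^{|\alpha|}|\mu(\alpha)|\Lambda_1^{|\alpha|}\lesssim1 ,
\end{equation}
where the sum is over all shapes. In particular $\|\zz_s\|\lesssim\sqrt\omega$ by Theorem~\ref{thm:apriori}. The proof now rests on two lemmas, each of which holds with probability $1-o(1)$.

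\begin{lemma}\label{lem:middle}
$\|Q_s\zz_s-\zz_s\|\le\frac12\big(\|\zz_s\|+n^{-1/5}\sqrt\omega\big)$ for all $s\le d$.
\end{lemma}

\begin{lemma}\label{lem:normalize}
$|y_\emptyset-1|\le\eps$, and $y_{\{i\}}\ge\lambda/2$ for all $i$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
The left side of \eqref{eq:dual} for the corrected moments is $\sum_\alpha\xi^{v(\alpha)}\mu(\alpha)T(\alpha)/(|I|!\,|J|!)$, where $\alpha$ has boundaries $I,J$. Apply Lemma~\ref{lem:factor} to every term. By \eqref{eq:sum} and Theorem~\ref{thm:apriori}, the total error is $\lesssim n^{-1/4}\omega$.

By Lemma~\ref{lem:mucut}, $\mu(\alpha)=\mu(\sigma_1)\mu(\gamma)\mu(\sigma_2)$. The edges inside the boundaries $A,B$ of $\gamma$ do not affect $\mu$. Summing over them gives $2^{2\binom s2-\binom{|A\cap B|}2}$ if $A$ and $B$ are cliques, and zero otherwise. Therefore
\[
\omega\,y_\emptyset-\sum_iy_{\{i\}}=\sum_{s=0}^d\frac{2^{\binom s2}}{s!}\ip{\zz_s,Q_s\zz_s}+o(\omega).
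\]
By Lemma~\ref{lem:middle}, $\ip{\zz_s,Q_s\zz_s}\ge-n^{-2/5}\omega$. Lemma~\ref{lem:normalize} now gives $(1+\eps+o(1))\,\omega\ge\lambda n/2$.
\end{proof}

For the rest of the section fix $s$ and write $\zz=\zz_s$. All middle shapes are admissible and have boundaries of size $s$. They may have edges inside their boundaries.

\subsection{Products of middle shapes}\label{sec:products}

Matrices whose separators are too small have large norm, but they nearly annihilate $\zz$.

\begin{lemma}\label{lem:lowrank}
Let $\beta$ have treewidth at most $13d$, boundaries of size $s$, and $\sep(\beta)\ge s-k$, where $k\ge1$. Then $\|M_\beta\zz\|\lesssim n^{k/2-1/4}\Lambda_1^{|\beta|}\sqrt\omega$.
\end{lemma}
\begin{proof}
Expanding the clique indicator in $\zz$ only toggles edges inside the second boundary of $\beta$. By \eqref{eq:sum}, it then suffices to bound $\|M_\beta u_\sigma\|$ by $n^{k/2-1/4}\Lambda_1^{|\beta|+|\sigma|}\sqrt\omega$, up to $n^{o(1)}$, for admissible strict $\sigma$. As before we may assume that $\beta\circ\sigma$ has at most $\log^2n$ vertices.

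By \eqref{eq:ie}, $M_\beta u_\sigma$ is the sum of $m\,u_{\beta\circ\sigma}$, where $m\lesssim1$, and a signed submatrix of $\hat M_\beta^{\sep(\beta)}$ applied to $u_\sigma^+$. The shape $\beta\circ\sigma$ is tame, and its separators have size at least $s-k$. By Lemmas~\ref{lem:norm} and~\ref{lem:overlap}, the two terms carry the factors $n^{k/4}$ and $n^{k/2}n^{-1/4}$.
\end{proof}

A term of $M_\alpha M_{\alpha'}$ is a pair of ribbons $R,R'$, where the second boundary of $R$ is the first boundary of $R'$. Take the symmetric difference of their edge sets. Let $U$ be the set of vertices that become isolated and lie in neither outer boundary. Deleting $U$ leaves the \emph{reduced ribbon}. Put $D=(V(R)\cap V(R'))\setminus U$. The set $D$ is a separator in both $R$ and $R'$, so $|D|\ge s$.

Call the pair \emph{tight} if $|D|=s$. In that case $D$ is a minimum separator of both ribbons, and their parts between $D$ and the common boundary cancel. The reduced ribbon is then an admissible middle ribbon, by Lemma~\ref{lem:mucut}.

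\begin{lemma}\label{lem:product}
There is $\Lambda_2\ge2\Lambda_1$ such that with probability $1-o(1)$ the following holds for all middle shapes $\alpha,\alpha'$. The sum $E$ of the non-tight terms of $M_\alpha M_{\alpha'}$ satisfies
\[
\|E\zz\|\lesssim n^{-1/4}\Lambda_2^{|\alpha|+|\alpha'|}\sqrt\omega .
\]
If $A=B$ in both shapes, then also $\|E\|\lesssim n^{-1/4}\Lambda_2^{|\alpha|+|\alpha'|}$.
\end{lemma}
\begin{proof}
Let $v=v(\alpha)+v(\alpha')$. Write the terms with $|D|=s+k$ as $\sum_\beta w_\beta M_\beta$, where $\beta$ is the shape of the reduced ribbon. We have $|\alpha|+|\alpha'|=|\beta|+2|U|+k$.

A pair is determined by its reduced ribbon, the choice of which of its vertices lie in $R$ and in $R'$, and the placement of the subgraph $R[U\cup D]$. So a reduced ribbon comes from at most $2^{O(v)}v^{|D|}n^{|U|}$ pairs. The shape $\beta$ is determined by the positions of $U$ and $D$ in the two shapes and the bijection between the copies of $D$. Hence
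\begin{equation}\label{eq:coef}
\sum_\beta w_\beta\le2^{O(v)}v^{2(s+k)}n^{-k/2}.
\end{equation}
If $v>\log^2n$, bound the full product and its tight part separately, using Lemma~\ref{lem:norm} and \eqref{eq:coef} with $k=0$. This gives $\|E\|\le n^{O(d)}2^{O(dv)}$, which is enough. So let $v\le\log^2n$.

For $k>9d$ use $\E\|M_\beta\|_F\le n^{d/2}$. By \eqref{eq:coef}, Markov's inequality and a union bound over $\alpha,\alpha'$, these terms have total norm at most $2^{O(dv)}/n$.

For $1\le k\le9d$, the treewidth of $\beta$ is at most $3d+|D|\le13d$. In each of $R$ and $R'$, follow $s$ disjoint paths from the outer boundary until they first reach a shared vertex. These paths survive in the reduced ribbon and end in $D$. The two systems share at least $2s-|D|$ endpoints, so $\sep(\beta)\ge s-k$. The first claim now follows from \eqref{eq:coef} and Lemma~\ref{lem:lowrank}. If $A=B$ in both shapes, then $\sep(\beta)=s$, and we use Lemma~\ref{lem:norm} instead.
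\end{proof}

Fix $\eta=2^{-O(d)}$ so small that $\sum_\alpha(\eta\Lambda_2)^{|\alpha|}\lesssim1$, summed over middle shapes. For a function $f$ on middle shapes, put
\[
M[f]=\sum_\alpha f(\alpha)M_\alpha,\qquad [f]=\max_\alpha\eta^{-|\alpha|}|f(\alpha)| .
\]

\subsection{Shapes without floating components}

In a middle ribbon, a \emph{floating component} is a component $C$ of $R-Z$ that contains no boundary vertex, where $Z$ is some minimum separator. These components are the only source of logarithmic factors, in the following sense.

\begin{lemma}\label{lem:logfree}
There is $\Lambda_3$ such that every middle shape $\gamma$ with $|\gamma|\ge1$ and no floating component satisfies, for all $f$,
\[
\|M_\gamma M[f]\zz\|\le2\Lambda_3^{|\gamma|}\|M[f]\zz\|+e,\qquad\text{where } e\lesssim n^{-1/4}(\Lambda_0\Lambda_3)^{|\gamma|}[f]\sqrt\omega .
\]
\end{lemma}
\begin{proof}
We count the tight pairs $R,R'$ with $R$ of shape $\gamma$ that give a fixed reduced ribbon. Since $\gamma$ has no floating component, $V(R)\setminus(U\cup D)$ is the reach of $D$ from the first boundary $A$. It has at most $|\gamma|$ vertices. The set $D$ takes one vertex from each of $s$ fixed disjoint paths, so there are at most $\binom{|\gamma|+s}s$ choices for it. There are then at most $3^{v(\gamma)}d^{|\gamma|}n^{|U|}$ ways to place $R[U\cup D]$, because the vertices of $D\cap A$ are already placed and $|D\setminus A|\le|\gamma|$. This determines the pair.

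So the tight part of $M_\gamma M[f]$ is $M[f']$, with $[f']\le\Lambda_3^{|\gamma|}[f]$ for a suitable $\Lambda_3\ge\Lambda_2$. By Lemma~\ref{lem:product}, the rest sends $\zz$ to a vector of norm at most $\Lambda_3^{|\gamma|}[f]\,e_0$, where $e_0\lesssim n^{-1/4}\sqrt\omega$. The same holds for $\gamma^T$.

Let $\Pi$ and $\Pi'$ project onto the right and left singular vectors of $M_\gamma$ with singular value at least $2\Lambda_3^{|\gamma|}$. Let $t$ be the maximum of $\|\Pi M[f]\zz\|$ and $\|\Pi'M[f]\zz\|$ over $[f]\le1$. For such $f$,
\[
2\Lambda_3^{|\gamma|}\|\Pi M[f]\zz\|\le\|\Pi'M_\gamma M[f]\zz\|\le\Lambda_3^{|\gamma|}(t+e_0),
\]
and likewise with $\Pi$ and $\Pi'$ exchanged. Hence $t\le e_0$. Now split $M[f]\zz$ along $\Pi$, and use $\|M_\gamma\|\lesssim\Lambda_0^{|\gamma|}$ on the part in its range.
\end{proof}

\subsection{Clouds}

Fix a set $X$ of positions in the boundary $A$. A \emph{cloud} on $X$ is a middle shape $\alpha$ with $A=B$ and no edge inside $A$, whose interior consists of $X$-components $C_1,\dots,C_j$. Lemma~\ref{lem:mucut} gives $\mu(\alpha)=c_j\prod_i\mu(C_i)$, where $\mu(C_i)$ is the weight of the cloud with the single component $C_i$. Define the diagonal matrix
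\[
D_X=\sum_{\text{clouds $\alpha$ on $X$ with }j\ge1}\xi^{|\alpha|}\mu(\alpha)M_\alpha .
\]

\begin{lemma}\label{lem:cloud}
$\|D_X\|\le\eps/2$.
\end{lemma}
\begin{proof}
Let $\mathcal E(t)$ be the sum over all clouds on $X$, including the empty one, with $c_j$ replaced by $t^j$. Let $t$ be real with $|t|\le\Xi$. The coefficients of $\mathcal E(\pm\mathrm it)$ are at most $(\Xi^5\xi)^{|\alpha|}$ in absolute value. By Lemma~\ref{lem:product}, for small $\xi$ the non-tight part of $\mathcal E(\mathrm it)\mathcal E(-\mathrm it)$ has norm $o(1)$.

In a tight pair, the two clouds share some whole components and are otherwise disjoint. Fix the shared components and the reduced cloud. If the reduced cloud is nonempty, the ways of distributing its components between the two factors cancel, because $\mathrm it+(-\mathrm it)=0$. What remains is a multiple of the identity. By Fact~\ref{fact:count}, it has size at most $\sum_{k\ge0}2^{O(dk)}(\Xi^5\xi)^{2k}\le2$ for small $\xi$.

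The two factors are complex conjugate diagonal matrices, so $\|\mathcal E(\mathrm it)\|\le2$. Finally $D_X=\sum_{k\ne0}a_k(\mathcal E(\mathrm ik\theta)-\mathrm{Id})$, and the lemma follows from \eqref{eq:c}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normalize}]
Taking $s=0$ gives $y_\emptyset=1+D_\emptyset$. Now take $s=1$. A graph rooted at $i$ is the union of a cloud on $\emptyset$ and a cloud on $\{i\}$. These unions are exactly the tight terms of $(\mathrm{Id}+D_\emptyset)(\mathrm{Id}+D_A)$. By Lemmas~\ref{lem:product} and~\ref{lem:cloud}, $y_{\{i\}}/\lambda\ge(1-\eps)^2-o(1)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:middle}}

Fix $s$ disjoint paths in a middle ribbon. Minimum separators lie on these paths and floating components avoid them. So distinct floating components are disjoint and non-adjacent. The \emph{frame} $\tau$ of a middle shape consists of the shape with its floating components deleted, together with the family $\cX$ of their neighborhoods. We write $|\tau|$ for the size of the remaining shape.

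The minimum separations of a middle shape correspond to those of the remaining shape that keep each $X\in\cX$ on one side. Hence the shapes with frame $\tau$ are exactly those obtained by attaching a nonempty cloud to each $X\in\cX$. Also, if a middle shape is cut along a minimum separator, its floating components are those of the two pieces. Indeed, a floating component lies in one piece, and its neighborhood lies in the separator of a meet or a join.

Let $\cW_\tau$ be the sum of $M_\alpha$ over the shapes $\alpha$ with frame $\tau$, where each cloud $\alpha_X$ in $\alpha$ contributes the weight $\xi^{|\alpha_X|}\mu(\alpha_X)$. If $\Xi^4\xi\le\eta\eps$, then $\cW_\tau=M[f]$ with $[f]\le\eta^{-|\tau|}\eps^{|\cX|}$.

\paragraph{Peeling a frame.}
If some $X\in\cX$ lies in $A$, we can \emph{peel a cloud} by removing $X$ from $\cX$.

Otherwise, suppose $|\tau|\ge1$, so that $A\ne B$ as sets. Choose a minimum separation $(V_1,V_2)$ of the frame whose separator $Z$ differs from $A$, with $V_1$ minimal. Every $X\in\cX$ lies in $V_2$. If not, the meet with a separation whose separator contains $X$ would contradict the minimality of $V_1$. So we can \emph{peel a piece} by writing $\tau=\gamma\circ\tau'$. Here $\gamma$ is the shape on $V_1$, which has no floating component and no minimum separators other than $A$ and $Z$. The frame $\tau'$ has the same family $\cX$ and no edge inside $Z$.

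Peel repeatedly and apply Lemma~\ref{lem:mucut}. For $\alpha$ with frame $\tau$, this shows that $\mu(\alpha)$ is the product of the weights of its clouds and a factor $\mu_\tau$ depending only on $\tau$, with $|\mu_\tau|\le\Xi^{4|\tau|}$.

\begin{lemma}\label{lem:chain}
There is $\Lambda_4$ such that every frame satisfies $\|\cW_\tau\zz\|\le\Lambda_4^{|\tau|}\eps^{|\cX|}\big(\|\zz\|+n^{-1/5}\sqrt\omega\big)$.
\end{lemma}
\begin{proof}
We use induction on $|\tau|+|\cX|$. Edges inside $A$ only change the signs of rows, so assume there are none. If $|\tau|=|\cX|=0$, then $\cW_\tau$ is a permutation matrix. In the other cases we bound $\|\cW_\tau\zz\|$ by half of the claimed quantity, plus errors that are $\lesssim n^{-1/4}\Lambda_4^{|\tau|}\eps^{|\cX|}\sqrt\omega$. For large $n$ such errors are smaller than the other half, uniformly in $\tau$.

Suppose we peel a cloud on $X$, leaving $\tau'$. Shapes with frame $\tau'$ have no $X$-component, so nothing can cancel in a tight term of $D_X\cW_{\tau'}$. The tight part is therefore $\cW_\tau$. Lemmas~\ref{lem:product} and~\ref{lem:cloud} complete this case.

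Suppose we peel a piece $\gamma$. In a tight term of $M_\gamma\cW_{\tau'}$, the set $D$ is $Z$ or $A$.
\begin{itemize}
\item If $D=Z$, nothing cancels. These terms add up to $m\cW_\tau$ for an integer $m\ge1$.
\item If $D=A$, all of $\gamma$ cancels, and the reduced ribbon has a frame $\tau''$ with $\gamma^T\circ\tau''=\tau'$. By the count in Lemma~\ref{lem:logfree}, there are at most $\Lambda_3^{|\gamma|}$ such frames. Each has $|\cX|$ clouds and is smaller than $\tau'$. For each of them, a reduced ribbon with $v$ vertices arises from $w(1-O(|\gamma|(v+|\gamma|)/n))\,n^{|\gamma|}$ ribbons of shape $\gamma$, where $w\le1$ depends only on $\gamma$. So these terms add up to $w\sum_{\tau''}\cW_{\tau''}$ and a matrix that is negligible by Lemma~\ref{lem:norm}.
\end{itemize}
By Lemmas~\ref{lem:product} and~\ref{lem:logfree}, up to errors of the allowed size,
\[
\|\cW_\tau\zz\|\le2\Lambda_3^{|\gamma|}\|\cW_{\tau'}\zz\|+\sum_{\tau''}\|\cW_{\tau''}\zz\| .
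\]
The induction closes with $\Lambda_4=6\Lambda_0\Lambda_3/\eta$.
\end{proof}

It remains to sum over frames. Group the terms of $Q_s$ by frame, and group together frames that differ only in the order of $B$. Since $\zz$ is symmetric, the at most $s!$ frames in a group give the same vector $\cW_\tau\zz$. The group with $|\tau|=|\cX|=0$ contributes exactly $\zz$. The power of $2$ in $Q_s$ is at most $2^{d|\tau|}$. With $x=2^d\Xi^4\Lambda_4\xi$, Lemma~\ref{lem:chain} gives
\[
\|Q_s\zz-\zz\|\le\big(\|\zz\|+n^{-1/5}\sqrt\omega\big)\sum_{\text{other groups}}x^{|\tau|}\eps^{|\cX|}.
\]

A group is determined by its peeling sequence. This alternates between a family of subsets of the current boundary and a piece, whose second boundary we order in one fixed way. The families have total weight $a=(1+\eps)^{2^d}\le e^{1/8}$. By Fact~\ref{fact:count}, the pieces have total weight at most $\sum_{k\ge1}2^{O(dk)}x^k$, which is at most $1/10$ for small $\xi$. So the sum is at most $a/(1-a/10)-1<1/2$. \qed

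\medskip
The numbers $\eps,\Xi,\eta,\Lambda_0,\dots,\Lambda_4$ do not depend on $\xi$, and each condition imposed on $\xi$ has the form $\xi\le2^{-O(d)}$. This completes the proof of the lower bound in Theorem~\ref{thm:main}.

\section{Optimality of the Bound}\label{sec:upper}

For completeness we recall the guessing argument of \cite{AKS98,FK03}, in the language of pseudo-expectations.

\begin{proposition}
For fixed $d$, with probability $1-o(1)$ we have $\SOS_{2d}(G)\le(2+o(1))\sqrt{n/2^{d-1}}$.
\end{proposition}
\begin{proof}
For a clique $T$, let $Y_T$ be the sum of $x_i$ over the common neighbors $i$ of $T$. With probability $1-o(1)$, for every $T$ of size $d-1$, the $\pm1$ adjacency matrix on these neighbors has norm at most $\rho=(2+o(1))\sqrt{n/2^{d-1}}$. This is the standard bound for Wigner matrices, together with concentration of the norm and a union bound. We claim that every feasible $\tE$ satisfies, for $|T|\le d-1$,
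\[
\tE[x_TY_T^2]\le(\rho+d-|T|)\,\tE[x_TY_T],\qquad \tE[x_TY_T]\le(\rho+d-|T|)\,\tE[x_T].
\]
The second inequality follows from the first by Cauchy--Schwarz. For $|T|=d-1$, the first follows from the norm bound, since $x_ix_j=g_{ij}x_ix_j$ on cliques. For smaller $T$, it follows by downward induction from $\tE[x_TY_T^2]=\sum_i\tE[x_{T\cup i}(1+Y_{T\cup i})]$. Take $T=\emptyset$.
\end{proof}

\end{document}
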